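# The Walsh–Carleson operator beyond $L\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p\le2$ and $q=p/(p-1)$. We prove that the $L^p\to L^{p,\infty}$ norm of the Walsh–Carleson operator lies between $cq^{3/4}$ and $Cq\,e^{-c\sqrt{\log q}}$. Consequently, Walsh–Fourier series converge almost everywhere in a class strictly larger than $L\log L$. We also show that they can diverge almost everywhere in $L(\log L)^\gamma$ for every $\gamma<3/4$.

## 1. Results

Let $r_k$ be the Rademacher functions on $[0,1)$. For $n=\sum n_k2^k$, let $w_n=\prod r_k^{n_k}$. Put
$$W_nf=\sum_{j<n}\langle f,w_j\rangle w_j,\qquad Wf=\sup_n|W_nf|.$$
Throughout, $\log$ has base 2 and all implied constants are absolute.

### Previous results

Di Plinio [1], improving on Sjölin, proved
$$\|W\|_{L^p\to L^{p,\infty}}\le \frac{C}{p-1},\qquad 1<p\le2.$$
He noted that this is sharp up to a doubly logarithmic factor if $L\log L$ is the optimal Orlicz space for $W$. Di Plinio and Fragkos [2] proved the same bound for trigonometric series.

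Sjölin and Soria [3], following Antonov, proved almost everywhere convergence of Walsh series in $L\log L\log\log\log L$. Bochkarev [4] proved divergence in $L\Psi(L)$ when $\Psi(t)=o(\sqrt{\log t})$. The recent survey [5] records these results as the state of the art for Walsh series.

For trigonometric series, a 2026 preprint of OpenAI [6] establishes convergence in $L\log L$, and Gabdullin [7] has matched Bochkarev's exponent $1/2$. According to [7], Hardy's bound $o(\log n)$ for the partial sums of an integrable function has not been improved, and Konyagin has conjectured the bound $o(\sqrt{\log n})$.

### New results

**Theorem 1.** There is $c_0>0$ such that, for $1<p\le2$ and $q=p/(p-1)$,
$$q^{3/4}\lesssim\|W\|_{L^p\to L^{p,\infty}}\lesssim \Theta(q):=q\,e^{-c_0\sqrt{\log q}}.$$

**Corollary 2.** Let $0<c<c_0$.

1. We have $W_nf\to f$ almost everywhere whenever
$$\int_0^1|f|\,\log(4+|f|)\,e^{-c\sqrt{\log\log(4+|f|)}}<\infty .$$
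2. If $f\in L^1$, then $W_nf=o\big(\log n\cdot e^{-c\sqrt{\log\log n}}\big)$ almost everywhere.
3. Let $\Psi\ge1$ be nondecreasing, with $\Psi(t)=o((\log t)^{3/4})$. There is $f$ with $\int|f|\Psi(|f|)<\infty$ and $Wf=\infty$ almost everywhere. There is also $g\in L^1$ with $\limsup_n|W_ng|/\Psi(n)=\infty$ almost everywhere.

Thus the Walsh $L\log L$ conjecture is true, but $L\log L$ is not optimal: convergence holds in $L\log L/(\log\log L)^N$ for every $N$. Moreover, the Walsh analogue of Konyagin's conjecture is false. We do not determine the exact order of the norm, and we make no claim about trigonometric series.

The upper bound comes from a martingale inequality. A *tree* $\mathcal T$ is a finite family of dyadic intervals obtained from $[0,1)$ by successive bisections, keeping all intervals that occur. Write $\mathcal T^\circ$ for the bisected intervals, $I_+,I_-$ for the left and right halves of $I$, and $I^\uparrow$ for the parent of $I$. A *martingale of laws* is a family of probability measures $(A_I)_{I\in\mathcal T}$ with $A_I=\frac12(A_{I_+}+A_{I_-})$ on $\mathcal T^\circ$. Set $\dot A_I=\frac12(A_{I_+}-A_{I_-})$, with $\dot A_I=0$ on leaves. Let $\chi(a,b)=(-1)^{a\cdot b}$.

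**Theorem 3.** There is $c_1>0$ such that, for any two martingales of laws $A,B$ on $G=\mathbb F_2^m$ indexed by the same tree,
$$\sum_{I\in\mathcal T}|I|\sum_{b\in G}B_I(b)\Big|\sum_{a\in G}\dot A_I(a)\chi(a,b)\Big|^2\lesssim m\,e^{-c_1\sqrt{\log m}}.$$

### External input and credits

Let $H$ denote Shannon entropy and $\mathrm{KL}$ relative entropy. The Ruzsa distance is $d[X;Y]=H(X+Y)-\frac12H(X)-\frac12H(Y)\ge0$, computed with independent copies. Beyond textbook facts, we use only the entropic polynomial Freiman–Ruzsa theorem.

**PFR** (Gowers–Green–Manners–Tao [8, Theorem 1.8]). *For random variables $X,Y$ in $\mathbb F_2^k$ there is a subspace $V$ whose uniform distribution $U_V$ satisfies $d[X;U_V]+d[Y;U_V]\le11\,d[X;Y]$.*

Several ideas are borrowed.

- Using PFR to study biased inner products is the approximate duality method of Ben-Sasson, Lovett and Ron-Zewi [9]. Lemma 4 also uses Tao's proof of the entropic Balog–Szemerédi–Gowers lemma [10].
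- Section 3.2 adapts the density-restoring partitions of Göös, Pitassi and Watson.
- Section 4 uses the entropy proof of Chang's lemma (Impagliazzo–Moore–Russell) and exceptional sets in the manner of Carleson and Hunt.
- Information is also counted along a dyadic tree in [6], though we use no result of that paper.
- The addresses in Section 5 are related to the digit matching in [7] and to the probabilistic rank bounds of Alman and Williams.

## 2. Spread measures are nearly orthogonal

**Lemma 4.** There is $C_0\ge1$ with the following property. Let $0<\lambda\le1/2$. Let $\mu,\nu$ be probability measures on $\mathbb F_2^d$ that give mass at most $4\cdot2^{-\lambda k}$ to each affine subspace of codimension $k$, for every $k$. Then the operator $Tg(y)=\sum_x\mu(x)g(x)\chi(x,y)$ satisfies
$$\|T\|_{L^2(\mu)\to L^2(\nu)}\le2^{1-\lambda^{C_0}d}.$$

*Proof.* Call $\mu$ *$(\lambda,\Gamma)$-spread* if, for every linear surjection $\pi:\mathbb F_2^d\to F$ and every law $\rho$ on $F$,
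$$H(\rho)+\Gamma\big(1+\mathrm{KL}(\rho\|\pi\mu)\big)\ge\lambda\dim F.\tag{1}$$
Since $H(\rho)+\mathrm{KL}(\rho\|\pi\mu)=-\sum\rho\log\pi\mu$, our measures are $(\lambda,2)$-spread.

*Claim.* If $\mu$ is $(\lambda,\Gamma)$-spread, with $\lambda\le1\le\Gamma$, then $\mu*\mu$ is $\big(\lambda+\lambda(1-\lambda)/66,\ 3\Gamma\big)$-spread.

To prove this, fix $\pi$, write $\mu$ for $\pi\mu$, and let $k=\dim F$. Take $\rho$ with $t:=1+\mathrm{KL}(\rho\|\mu*\mu)<\infty$. Let $(X,Y)$ have the symmetric law
$$\mu(x)\mu(y)\,\frac{\rho(x+y)}{(\mu*\mu)(x+y)}.$$
Then $X+Y$ has law $\rho$. Put $h=H(X)$, and let $\iota$ be the mutual information of $X$ and $Y$. Computing the relative entropy of $(X,Y)$ with respect to $\mu\otimes\mu$ gives
$$\iota+2\,\mathrm{KL}(X\|\mu)=t-1.$$

Given $(X,Y)=(x,y)$, sample $X'\sim(X\mid Y=y)$ and $Y'\sim(Y\mid X=x)$ independently. The four variables have joint entropy $4h-3\iota$. Each of the tuples $(X',Y')$ and $(X+Y,X'+Y,X+Y')$ determines $X'+Y'$, and together they determine all four variables. Submodularity gives
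$$H(X'+Y')\le 2h+3H(\rho)-(4h-3\iota).$$
Write $X'_{xy},Y'_{xy}$ for the conditioned variables. Their average entropy is $h-\iota$, so
$$\mathbb E\,d[X'_{xy};Y'_{xy}]\le3(H(\rho)-h)+4t.$$

Apply PFR to each pair $X'_{xy},Y'_{xy}$, obtaining a subspace $V$. With $Z=X'_{xy}$,
$$2d[Z;U_V]=H(Z\bmod V)+\big[H(Z\bmod V)+\dim V-H(Z)\big],$$
and both summands are nonnegative. Hence (1) for $F/V$, with data processing, yields
$$\lambda(k-H(Z))\le2d[Z;U_V]+\Gamma\big(1+\mathrm{KL}(Z\|\mu)\big).$$
The average of $\mathrm{KL}(Z\|\mu)$ is $\iota+\mathrm{KL}(X\|\mu)\le t-1$. Averaging therefore gives
$$\lambda(k-h)\le66(H(\rho)-h)+89\Gamma t.$$
Also $h\ge\lambda k-\Gamma t$ by (1). Substituting, we obtain
$$H(\rho)+3\Gamma t\ge\lambda k\big(1+(1-\lambda)/66\big),$$
which proves the claim.

Iterate the claim $j$ times, for a suitable $1\le j\lesssim\log(1/\lambda)$. With $r=2^j$ and $\Gamma=2\cdot3^j$, both $P=\mu^{*r}$ and $P'=\nu^{*r}$ are $(3/4,\Gamma)$-spread. Put $\alpha=\Gamma/(\Gamma-1)$. Taking $\rho$ proportional to $P^\alpha$ in (1) gives
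$$\|P\|_{\ell^\alpha}\le2^{1-3d/(4\Gamma)},$$
and likewise for $P'$. By Hölder and Hausdorff–Young,
$$\beta(r):=\sum_{x,y}\mu^{*r}(x)\nu^{*r}(y)\chi(x,y)\le2^{d/\Gamma}\|P\|_{\ell^\alpha}\|P'\|_{\ell^\alpha}\le4\cdot2^{-d/(2\Gamma)}.$$
Finally, $\|T\|^4\le\operatorname{tr}\big((T^*T)^2\big)=\beta(2)$. Two applications of Cauchy–Schwarz give $\beta(s)^4\le\beta(2s)$ for every $s$. Thus $\|T\|^{r^2}\le\beta(r)$. Since $2\Gamma r^2\le\lambda^{-C_0}$ for a suitable $C_0$, the lemma follows. ∎

## 3. Proof of Theorem 3

We attach to each $a$ and each $b$ a subspace in which its law is spread. If these subspaces pair with large rank, Lemma 4 applies. For most other pairs we find a subspace $L$ such that the tree reveals little information about either $a\bmod L$ or $b\bmod L^\perp$. A convexity argument then finishes the proof.

### 3.1. Bookkeeping

By continuity, we may assume that all $A_I$ and $B_I$ have full support. Write $\dot A_I=\phi_IA_I$ and $\dot B_I=\psi_IB_I$. Norms of $\phi_I,\psi_I$ and of their conditional expectations are taken in $L^2(A_I)$ and $L^2(B_I)$ respectively.

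All constructions proceed from the root downwards. The root has a fictitious parent. Unless stated otherwise, partitions at this parent are trivial and subspaces equal $G$.

Suppose that $c_I:G\to[0,\infty)$ equals a constant $c_*$ at the fictitious parent. The martingale property and telescoping give
$$\sum_I|I|\,\mathbb E_{A_I}(c_{I^\uparrow}-c_I)\le c_*.\tag{2}$$

Suppose next that $\mathcal P_I$ are partitions of $G$, each refining $\mathcal P_{I^\uparrow}$. Define
$$\operatorname{cost}_A(\mathcal P)=\sum_I|I|\,H_{A_I}(\mathcal P_I\mid\mathcal P_{I^\uparrow}),\qquad 
\delta_I=H_{A_I}(\mathcal P_I)-\tfrac12\sum_\pm H_{A_{I_\pm}}(\mathcal P_I).$$
Then
$$\frac12\sum_I|I|\,\|\mathbb E_{A_I}(\phi_I\mid\mathcal P_I)\|^2\le\sum_{I\in\mathcal T^\circ}|I|\delta_I\le\operatorname{cost}_A(\mathcal P).\tag{3}$$
The first inequality follows from $\sum_\pm(1\pm u)\log(1\pm u)\ge u^2$, and the second by telescoping. The same statements hold for $B$. Partitions into points give
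$$\sum_I|I|\|\phi_I\|^2\le2m,\qquad\sum_I|I|\|\psi_I\|^2\le2m.\tag{4}$$
In particular, the sum in Theorem 3 is at most $2m$, so we may assume that $m$ is large.

Set
$$\lambda=m^{-1/(2C_0+2)},\quad K=\lambda m,\quad\theta=\tfrac1{16},\quad\varepsilon=\theta^{2J},\quad R=\varepsilon^{-4},\quad D_s=mR^{-s},$$
where $J$ is the largest integer for which $R^{4J+3}\le1/\lambda$. Then $J\asymp\sqrt{\log m}$, and
$$K\le\varepsilon m,\qquad R^{2J+1}\le\varepsilon m,\qquad KR^s\le\theta^JD_s\quad(s\le2J+1).\tag{5}$$
For subspaces $V,U\subset G$, denote the rank of their pairing by
$$\operatorname{rk}(V,U)=\dim V/(V\cap U^\perp)=\dim U/(U\cap V^\perp).$$

### 3.2. Fine cells

At $I$, choose a partition $\mathcal A_I$ refining $\mathcal A_{I^\uparrow}$ and subspaces $V_I(a)\subset V_{I^\uparrow}(a)$. Require that $V_I$ be constant on each cell and that each cell lie in one coset of its subspace. Among such choices, minimize
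$$H_{A_I}(\mathcal A_I)+\lambda\,\mathbb E_{A_I}\dim V_I.$$
Construct $\mathcal B_I$ and $U_I(b)$ from $B$ in the same way. Comparing with the parent's choice and using (2) gives
$$\operatorname{cost}_A(\mathcal A)\le K,\qquad\operatorname{cost}_B(\mathcal B)\le K.\tag{6}$$

Let $\gamma\in\mathcal A_I$, and let $V'\subset V_I(\gamma)$ have codimension $k$. Suppose a coset of $V'$ has conditional mass $t>0$ in $\gamma$. Split off that part of $\gamma$ and assign it the subspace $V'$. The entropy increases by at most $A_I(\gamma)t\log(e/t)$, while the second term decreases by $A_I(\gamma)t\lambda k$. Minimality gives $t\le e2^{-\lambda k}$. The same holds in the cells of $\mathcal B_I$.

Call $(a,b)$ *resonant at $I$* if $\operatorname{rk}(V_I(a),U_I(b))\le K$. For $E\subset G$, put
$$x_I(E,b)=\sum_{a\in E}\dot A_I(a)\chi(a,b).$$
Consider a nonresonant pair of cells, with subspaces $V,U$. Up to signs depending on one variable only, $\chi$ on this pair is the perfect pairing of $V/(V\cap U^\perp)$ with $U/(U\cap V^\perp)$. Lemma 4 applies to the translated and projected conditional laws, with $d>K$. Since $\lambda^{C_0}K=\sqrt m$, summing over pairs of cells gives
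$$\sum_bB_I(b)\sum_{\substack{\gamma\in\mathcal A_I\\(\gamma,b)\text{ nonresonant}}}\frac{x_I(\gamma,b)^2}{A_I(\gamma)}\le4^{1-\sqrt m}\|\phi_I\|^2.\tag{7}$$

### 3.3. Coarse cells and good levels

For $1\le s\le2J+1$, we construct partitions $\mathcal P_I^s$ and subspaces $V_I^s(a)$ that are constant on their cells. Start at $I$ with the parent's data. Suppose that, for some $s$ and $b$, the set
$$E=\{a:(a,b)\text{ is resonant at }I,\ \operatorname{rk}(V^s(a),U_I(b))>D_s\}$$
has $A_I(E)>\varepsilon$. Then make a *cut at level $s$*: replace $V^s(a)$ by $V^s(a)\cap U_I(b)^\perp$ on $E$, and refine every $\mathcal P^t$ with $t\ge s$ by $\{E,E^c\}$. Repeat until no cut is possible.

Each cut at level $s$ lowers $\mathbb E_{A_I}\dim V^s$ by at least $\varepsilon D_s$, so the procedure stops. Let $n_I^s$ count the cuts at $I$ of level at most $s$. Each cut adds at most one bit of entropy, so (2) gives
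$$\operatorname{cost}_A(\mathcal P^s)\le\sum_I|I|n_I^s\le2R^s/\varepsilon.\tag{8}$$
By induction, $\mathcal P_I^{s+1}$ refines $\mathcal P_I^s$, and $\mathcal A_I$ refines all these partitions.

Along the path to $I$, a given $a$ belongs to at most $m/D_s=R^s$ cut sets of level $s$. Each such cut uses a subspace $U$ with $\operatorname{rk}(V_I(a),U)\le K$, because the fine subspaces decrease along the path. Hence
$$\dim V_I(a)/\big(V_I(a)\cap V_I^s(a)\big)\le KR^s.\tag{9}$$

Fix $I$ and $b$, and put
$$E_s=\{a:\operatorname{rk}(V_I^s(a),U_I(b))\le D_s\},\qquad p_s=A_I(E_{s+1}\mid\mathcal P_I^s).$$
Call a level $s\le2J$ *good for $(a,b)$ at $I$* if $p_s(a)\ge1-\theta/2=31/32$.

Each $E_s$ is $\mathcal P_I^s$-measurable. Successive conditioning, with $0/0=0$, shows that
$$\mathbb E_{A_I}\prod_{s=1}^{2J}\frac{\mathbf 1_{E_{s+1}}}{p_s}\le1.$$
Thus the points of $\bigcap_sE_{s+1}$ with fewer than $J$ good levels have mass at most $(31/32)^J$. Since no cut is possible, the resonant points outside any one $E_s$ have mass at most $\varepsilon$. The resonant points with fewer than $J$ good levels therefore have mass at most
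$$\eta=(31/32)^J+2J\varepsilon.$$

For $\Sigma=\{s_1<\dots<s_J\}\subset\{1,\dots,2J\}$, call $(a,b)$ *$\Sigma$-good at $I$* if every $s_j$ is good. This depends only on the $\mathcal P_I^{s_J}$-cell of $a$ and the $\mathcal B_I$-cell of $b$. We will prove
$$\mathcal S_\Sigma:=\sum_I|I|\sum_bB_I(b)\sum_{\substack{\gamma\in\mathcal A_I\\(\gamma,b)\ \Sigma\text{-good}}}\frac{x_I(\gamma,b)^2}{A_I(\gamma)}\lesssim\sqrt{J\varepsilon}\,m.\tag{10}$$

This suffices. Split $x_I(G,b)$ into the nonresonant cells, the resonant cells with fewer than $J$ good levels, and the remaining cells. There are at most $4^J$ sets $\Sigma$. By Cauchy–Schwarz, (4), (7) and (10), the sum in Theorem 3 is
$$\lesssim\big(4^{-\sqrt m}+\eta+4^J\sqrt J\,16^{-J}\big)m\lesssim(31/32)^Jm.$$

For the rest of this section, fix $\Sigma$ and write $\mathcal R_I^j=\mathcal P_I^{s_j}$.

### 3.4. Towers of subspaces

A *tower at $I$* is a family of subspaces
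$$0=L_0\subset L_1(a)\subset\dots\subset L_J(a),$$
with $L_j$ constant on the cells of $\mathcal R_I^j$. Its *price* is
$$c(a)=\sum_{j=1}^J\theta^{J-j+1}\dim\big(L_j(a)/L_{j-1}(a)\big).$$
Its partition $\mathcal Q$ is obtained by cutting each $\gamma\in\mathcal A_I$ along the cosets of $L_J(\gamma)$.

At the fictitious parent, take $L_1=\dots=L_J=G$, which has price $\theta^Jm$. At $I$, choose a tower $(L_{j,I})$ with $L_{j,I}\subset L_{j,I^\uparrow}$ that minimizes $H_{A_I}(\mathcal Q)+\mathbb E_{A_I}c$. The parent's tower is a competitor, and its partition at $I$ is $\mathcal Q_{I^\uparrow}\vee\mathcal A_I$. Thus (2) and (6) give
$$\operatorname{cost}_A(\mathcal Q)\le K+\theta^Jm\le2\sqrt\varepsilon\,m.\tag{11}$$

**Lemma 5.** If $s_j$ is good for $(a,b)$ at $I$, and $U=U_I(b)$, then
$$z:=\operatorname{rk}(L_{j,I}(a),U)-\operatorname{rk}(L_{j-1,I}(a),U)\le64D_{s_j+1}.$$

*Proof.* Omit $I$ from the notation, put $s=s_j$, and let $\alpha$ be the $\mathcal P^s$-cell of $a$. The subspaces $L_j$ and $Y=L_{j-1}+U^\perp$ are constant on $\alpha$. For $a'\in\alpha$, put $X(a')=Y+V^{s+1}(a')$. Modify the tower on $\alpha$ by
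$$L_j'=L_j\cap Y,\qquad L_i'(a')=L_i(a')\cap X(a')\quad(i>j).$$
This is an admissible tower, since $s_i\ge s+1$ for $i>j$.

The codimension of $L_j'$ in $L_j$ is $z$. Moreover,
$$e(a'):=\dim\big((L_j\cap X(a'))/L_j'\big)\le\min\{z,\operatorname{rk}(V^{s+1}(a'),U)\}.$$
Since $s$ is good, $\mathbb E(e\mid\alpha)\le\theta z/2+D_{s+1}$.

On $\alpha$, the $j$th term of the price falls by $\theta^{J-j+1}z$. To bound the other changes, note that the $\mathcal Q$-cell of $a'$ lies in a coset of $V(a')\cap L_J(a')$.

- If $j<J$, the next term of the price rises by at most $\theta^{J-j}e(a')$, and later terms do not rise. By (9), each $\mathcal Q$-cell in $\alpha$ splits into at most $2^{KR^{s+1}}$ parts.
- If $j=J$, no other term of the price changes. By (9), the $\mathcal Q$-cell of $a'$ splits into at most $2^{KR^{s+1}+e(a')}$ parts.

In both cases minimality implies
$$\theta^{J-j+1}z\le\theta^{J-j}(\theta z/2+D_{s+1})+KR^{s+1}.$$
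By (5), this gives $\theta z/2\le2D_{s+1}$. ∎

### 3.5. The information needed about $b$

For $j=1,\dots,J$, define the *$j$-marked* nodes as follows. The root is $j$-marked. Let $I$ be another node, and let $I'$ be its nearest $j$-marked strict ancestor. Then $I$ is $j$-marked if at least one of the following holds:

- (a) $j>1$ and $I$ is $(j-1)$-marked;
- (b) $\mathcal R_I^j\ne\mathcal R_{I^\uparrow}^j$;
- (c) $\sum_{\alpha\in\mathcal R_{I'}^j}|A_I(\alpha)-A_{I'}(\alpha)|>\varepsilon$.

A *$j$-epoch* consists of a $j$-marked node, called its top, and the descendants reached before the next $j$-mark. The partition $\mathcal R^j$ is constant on each $j$-epoch. We claim that the total length $N_j$ of the $j$-marked nodes satisfies
$$N_j\lesssim\varepsilon^{-3}R^{s_j}.\tag{12}$$

Nodes of type (b) have total length at most $2R^{s_j}/\varepsilon$, by (8). For type (c), consider an epoch with top $I'$. The next $j$-marked nodes, together with the leaves of $\mathcal T$ in the epoch, form a partition $\{I''\}$ of $I'$. The sum of $|I|\delta_I$ over the bisected nodes of the epoch, computed for $\mathcal R^j$, telescopes to
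$$\sum_{I''}|I''|\,\mathrm{KL}(A_{I''}\|A_{I'}),$$
where both laws are restricted to $\mathcal R_{I'}^j$. By Pinsker's inequality, (3) and (8), nodes of type (c) have total length at most $4\varepsilon^{-3}R^{s_j}$. Hence $N_j\le N_{j-1}+6\varepsilon^{-3}R^{s_j}$, with $N_0=1$. This proves (12).

For $\alpha\in\mathcal R_I^J$, call $b$ *active for $(I,\alpha)$* if $(\alpha,b)$ is $\Sigma$-good at some $I'\supseteq I$ in the same $J$-epoch. Let $\mathcal Y_{I,\alpha}$ be the partition of $G$ into the inactive set and the classes of active $b$ modulo $L_{J,I}(\alpha)^\perp$. Put
$$y_{I,\alpha}=\|\mathbb E_{B_I}(\psi_I\mid\mathcal Y_{I,\alpha})\|.$$

**Lemma 6.** We have
$$\sum_I|I|\sum_{\alpha\in\mathcal R^J_I}A_I(\alpha)\,y_{I,\alpha}^2\lesssim J\varepsilon m.$$

*Proof.* Choose random nested cells $G=\alpha_I^0\supset\alpha_I^1\supset\dots\supset\alpha_I^J$, with $\alpha_I^j\in\mathcal R_I^j$. If $I$ is $j$-marked, sample $\alpha_I^j$ from $A_I(\cdot\mid\alpha_I^{j-1})$. Otherwise keep the parent's cell.

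By (c) and induction on $j$, the law of $\alpha_I^j$ is within $j\varepsilon$ of $A_I$ in $\ell^1(\mathcal R_I^j)$. Therefore
$$\sum_\alpha A_I(\alpha)y_{I,\alpha}^2\le\mathbb E\,y_{I,\alpha_I^J}^2+J\varepsilon\|\psi_I\|^2.$$
By (4), it suffices to prove $\sum_I|I|\,y^2_{I,\alpha_I^J}\lesssim J\varepsilon m$ for each fixed outcome of the sampling.

Call $I$ *useful for $b$* if $(\alpha_I^J,b)$ is $\Sigma$-good at $I$. Define the subspace
$$X_I(b)=\sum_{I'\supseteq I,\ I'\text{ useful for }b}L_{J,I'}(\alpha_{I'}^J),$$
which is $0$ at the fictitious parent. It is constant on the cells of $\mathcal B_I$. Cut each such cell along the cosets of $X_I^\perp$, and call the resulting partition $\mathcal Z_I$. It refines $\mathcal Z_{I^\uparrow}$. It also refines $\mathcal Y_{I,\alpha_I^J}$, because the active set is $\mathcal B_I$-measurable and the towers decrease. By (3), it remains to bound $\operatorname{cost}_B(\mathcal Z)$.

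The cell of $b$ in $\mathcal Z_{I^\uparrow}\vee\mathcal B_I$ lies in a coset of $U_I(b)\cap X_{I^\uparrow}(b)^\perp$. It therefore splits into at most $2^{g_I(b)}$ cells of $\mathcal Z_I$, where
$$g_I(b)=\operatorname{rk}(X_I(b),U_I(b))-\operatorname{rk}(X_{I^\uparrow}(b),U_I(b)).$$
This vanishes unless $I$ is useful for $b$. In that case, let $i$ be the largest index such that $I$ has a useful strict ancestor in its own $i$-epoch, with $i=0$ if there is none. The cell $\alpha^i$ is constant on that epoch, so $X_{I^\uparrow}(b)\supset L_{i,I}(\alpha_I^J)$. Lemma 5 gives
$$g_I(b)\le64\sum_{j>i}D_{s_j+1}.$$

For each $j>i$, the interval $I$ is maximal among the intervals useful for $b$ in its $j$-epoch. In an epoch with top $I'$, these maximal intervals are disjoint. Their sum of $|I|B_I(b)$ is thus at most $|I'|B_{I'}(b)$. Summing over $b$ and over epochs, and using (6) and (12), we obtain
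$$\operatorname{cost}_B(\mathcal Z)\le K+64\sum_jN_jD_{s_j+1}\lesssim K+\frac{Jm}{\varepsilon^3R}\lesssim J\varepsilon m.\qquad∎$$

### 3.6. Proof of (10)

For $\omega\in\mathcal Q_I$, put
$$u_\omega=\mathbb E_{A_I}(\chi(\cdot,b)\mid\omega),\qquad v_\omega=x_I(\omega,b)-u_\omega\dot A_I(\omega).$$
For $\alpha\in\mathcal R_I^J$, define the following functions of $(\alpha,b)$:
$$Q_I=\sum_{\omega\subset\alpha}A_I(\omega)u_\omega^2,\qquad 
\Lambda_I=\sum_{\omega\subset\alpha}\big(2u_\omega x_I(\omega,b)-u_\omega^2\dot A_I(\omega)\big),\qquad
\rho_I=\sum_{\omega\subset\alpha}\frac{v_\omega^2}{A_I(\omega)}.$$
Let $\sum'$ denote summation over the pairs $(\alpha,b)$ active at $I$. Every $\Sigma$-good pair is active. Cauchy–Schwarz, (3) and (11) therefore give
$$\mathcal S_\Sigma\le8\sqrt\varepsilon\,m+2\sum_I|I|\sum{}'B_I(b)\rho_I.\tag{13}$$

For $I\in\mathcal T^\circ$, define $Q_I^\pm$ as $Q_I$, using the law $A_{I_\pm}$ but the same partition $\mathcal Q_I$. Since
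$$\sum_{a\in\omega}A_{I_\pm}(a)\chi(a,b)=u_\omega A_{I_\pm}(\omega)\pm v_\omega$$
and $A_{I_\pm}\le2A_I$, expanding the square gives
$$Q_I^\pm\ge Q_I\pm\Lambda_I+\tfrac12\rho_I.\tag{14}$$

Set $F_I=\sum'B_I(b)Q_I$ and $F_I^\pm=\sum'B_{I_\pm}(b)Q_I^\pm$. These numbers lie in $[0,1]$. If $I_\pm$ is not $J$-marked, then $F_I^\pm\le F_{I_\pm}$. Indeed, the cells $\alpha$ are unchanged, the active sets grow, and refining $\mathcal Q_I$ can only increase $Q_I^\pm$.

Multiply (14) by $\frac12|I|B_{I_\pm}(b)$ and sum over signs, active pairs and $I$. Telescoping yields
$$\frac12\sum_I|I|\sum{}'B_I(b)\rho_I\le1+N_J+\sum_I|I|\,\Big|\sum{}'\dot B_I(b)\Lambda_I\Big|.\tag{15}$$

Adding an element of $L_{J,I}(\alpha)^\perp$ to $b$ multiplies $u_\omega$ and $x_I(\omega,b)$ by the same sign. Hence, for fixed $\alpha$, the function $\Lambda_I\mathbf 1_{\rm active}$ is $\mathcal Y_{I,\alpha}$-measurable. It is bounded by $3\sum_{a\in\alpha}A_I(a)|\phi_I(a)|$. It follows that
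$$\Big|\sum{}'\dot B_I(b)\Lambda_I\Big|\le3\sum_\alpha y_{I,\alpha}\sum_{a\in\alpha}A_I(a)|\phi_I(a)|\le3\|\phi_I\|\Big(\sum_\alpha A_I(\alpha)y_{I,\alpha}^2\Big)^{1/2}.$$
By (4) and Lemma 6, the last term of (15) is $O(\sqrt{J\varepsilon}\,m)$. By (5) and (12), $1+N_J\lesssim\varepsilon m$. Together with (13), this proves (10), and hence Theorem 3. ∎

## 4. The upper bound in Theorem 1

Write $\langle\cdot\rangle_I$ for the average over $I$, and put
$$h_I=\mathbf 1_{I_+}-\mathbf 1_{I_-},\qquad u_I(n)=\langle fw_n\rangle_I,\qquad d_I(n)=\tfrac12\big(u_{I_+}(n)-u_{I_-}(n)\big).$$
If $|I|=2^{-k}$, let $n_I=n_k$. Paley's identity states that
$$W_nf=w_n\sum_In_Id_I(n)h_I.\tag{16}$$
It holds because $j<n$ exactly when $n_k=1$ at the highest digit $k$ where $j$ and $n$ differ.

**Proposition 7.** There are absolute $c_0,C>0$ such that every dyadic step function $f\ge0$ satisfies
$$|\{Wf>C\Theta(q)\|f\|_p\}|\le1/32.$$

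*Proof.* Normalize $\|f\|_p^p=\delta:=10^{-3}$. Choose $\ell$ so that $f$ is constant on dyadic intervals of length $2^{1-\ell}$. Only $n<2^\ell$ need be considered.

Form a tree $\mathcal T$ by bisecting $I$ whenever $|I|>2^{-\ell}$ and $\langle f^p\rangle_I\le1/2$. Every node has $\langle f^p\rangle_I\le1$, and hence $\langle f\rangle_I\le1$. The leaves longer than $2^{-\ell}$ form an exceptional set of measure at most $2\delta$. Choose $\sigma=2^{-j_0}$, with $j_0\ge1$, such that
$$\sigma^4\asymp e^{-c_1\sqrt{\log q}}.$$

**Step 1: maximal tiles.** A *tile* is a pair $(I,n)$ with $I\in\mathcal T$ and $n<2^\ell$. Write $(I,n)\preceq(I',n')$ if $I\subset I'$ and $w_nw_{n'}$ is constant on $I$. In that case, for all $I''\subset I$, we have $n_{I''}=n'_{I''}$ and $u_{I''}(n)=\pm u_{I''}(n')$, with a fixed sign. For incomparable tiles, the functions $w_n\mathbf 1_I$ are orthogonal.

For $0<t<1$, let $\mathcal M_t$ contain one representative of each maximal equivalence class among the tiles with $|u_I(n)|>t$. Put $T=(2/t)^{q-1}$. On every node, $\langle f\mathbf 1_{f>T}\rangle_I\le T^{1-p}=t/2$. Also $\|f\mathbf 1_{f\le T}\|_2^2\le T$. Bessel's inequality gives
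$$\sum_{(I,n)\in\mathcal M_t}|I|\le(2/t)^{q+1}.\tag{17}$$

**Step 2: reduction to finite dimension.** Give each node $I$ a list of Walsh functions. Start from its parent's list, or from the empty list at the root. Append $w_n$ whenever $|u_I(n)|>\sigma$ and $w_n|_I$ is not, up to sign, a product of members of the list. Continue as long as possible.

An appended function has mean zero on each atom of the partition of $I$ generated by the previous list. Suppose $f$ and $fw_n$ have averages $v$ and $u$ on such an atom. It splits into two parts of equal measure, on which $f$ has averages $v\pm u$, and
$$\tfrac12\sum_\pm(v\pm u)\ln(v\pm u)-v\ln v\ge \frac{u^2}{2v}.$$
Let $g$ be the conditional expectation of $f$ on the current partition of $[0,1)$. By Cauchy–Schwarz and $\langle f\rangle_I\le1$, each addition at $I$ raises $\int g\ln g$ by at least $|I|\sigma^2/2$. Bisection does not lower this integral. Moreover,
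$$-1\le\int g\ln g\le\int f\ln^+f\le q-1.$$
Thus the average length of a leaf's list is at most $2q/\sigma^2$. Put $m=\lceil2q/(\delta\sigma^2)\rceil$. The union $\Omega$ of the leaves whose lists have length at most $m$ satisfies $|\Omega|\ge1-\delta$.

Define $a(y)\in\mathbb F_2^m$ by letting $(-1)^{a_i(y)}$ be the value at $y$ of the $i$th function in the list of the leaf containing $y$. Put $a_i(y)=0$ if there is no such function. Let $\bar f\le1$ be the average of $f$ on each leaf. Then
$$A_I(a,0)=\Big\langle\mathbf 1_{a(\cdot)=a}\Big(f+\frac{1-\bar f}2\Big)\Big\rangle_I,\qquad A_I(a,1)=\Big\langle\mathbf 1_{a(\cdot)=a}\frac{1-\bar f}2\Big\rangle_I$$
defines a martingale of laws on $\mathbb F_2^{m+1}$. The Fourier coefficient of $A_I$ at $(b,1)$ is $\langle f\chi(a(\cdot),b)\rangle_I$.

Define
$$S(x)^2=\max_{(I',n')\in\mathcal M_\sigma}\ \sum_{I\in\mathcal T^\circ,\ x\in I\subset I'}d_I(n')^2,$$
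where an empty maximum is zero. For $x\in\Omega$ with $S(x)>0$, choose a maximizing tile $(I',n')$, depending only on the leaf of $x$. The list of $I'$ has length at most $m$ and begins the list of every leaf in $I'$. So there is $b(x)\in\mathbb F_2^m$ with $w_{n'}=\pm\chi(a(\cdot),b(x))$ on $I'$. Put $b(x)=0$ for all other $x$.

Let $B_I$ be the law of $(b(x),1)$ for $x$ uniform in $I$. Theorem 3 gives
$$\int_\Omega S^2\lesssim m\,e^{-c_1\sqrt{\log q}}\lesssim\sigma^2q.$$
Hence $S^2\lesssim\sigma^2q$ outside a set of measure $2\delta$.

**Step 3: large coefficients.** For $(I',n')\in\mathcal M_\sigma$, let $M_k$ be the partial sums, ordered by scale, of
$$\sum_{I\in\mathcal T^\circ,\ I\subset I'}n'_Id_I(n')h_I.\tag{18}$$
Let $[M]_k\le S^2$ be their quadratic variation. Since $\cosh u\le e^{u^2/2}$, the processes $\exp(\pm M_k/\sigma-[M]_k/(2\sigma^2))$ are supermartingales on $I'$. Therefore
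$$\max_k|M_k|\le\sigma y+\frac{S^2}{2\sigma}$$
outside a set of measure $2e^{-y}|I'|$. Take $y=Cq\log(2/\sigma)$ and use (17). Outside a further set of measure $\delta$, all these partial sums are $O(q\sigma\log(2/\sigma))$.

**Step 4: small coefficients.** Let $t=2^{-j}$ with $j\ge j_0$, and let $(I',n')\in\mathcal M_{t/2}$. In (18), keep only the terms with $|u_I(n')|\le t$ and $|d_I(n')|\le2t$.

The convex function $\sqrt{u^2+t^2}$ is at most 2 on $[-1,1]$. Its second derivative is at least $1/(32t)$ on $[-3t,3t]$. Applying it to the martingale $u_I(n')$ and telescoping shows that
$$\sum_{I\subset I_0,\ I\text{ kept}}|I|\,d_I(n')^2\lesssim t|I_0|$$
for every dyadic $I_0\subset I'$. So the restricted sum has dyadic BMO norm $O(\sqrt t)$.

By the John–Nirenberg and Doob inequalities, its maximal partial sum exceeds $y\sqrt t$ on a set of measure at most $Ce^{-cy}|I'|$. Take $y=C'jq$ and use (17). Outside a set of measure $\delta2^{-j}$, all these restricted partial sums are $O(jq2^{-j/2})$.

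**Step 5: assembly.** The exceptional sets have total measure at most $6\delta<1/32$. Fix $x$ outside them and $n<2^\ell$. Let $I_k\ni x$ have length $2^{-k}$, and put $u_k=u_{I_k}(n)$ and $u_k^*=\max_{i\le k}|u_i|\le1$. By (16),
$$|W_nf(x)|=\Big|\sum_{k<\ell}n_k(u_{k+1}-u_k)\Big|.$$
Divide the indices $k<\ell$ into consecutive blocks according to $u_k^*$.

- On the block $u_k^*>\sigma$, the first tile $(I_k,n)$ lies below a member of $\mathcal M_\sigma$. Up to sign, the block sum is a difference of two partial sums from Step 3.
- On a block $t/2<u_k^*\le t$, where $t=2^{-j}\le\sigma$, the first tile lies below a member of $\mathcal M_{t/2}$. Every term but the last has $|u_k|,|u_{k+1}|\le t$. Up to sign, these terms form a difference of two partial sums from Step 4.
- On the block $u_k^*=0$, every term but the last vanishes.

Each omitted last term is at most $2u_{k+1}^*$. Apart from the case $k+1=\ell$, the indices $k+1$ lie in distinct blocks, so these terms sum to $O(1)$. Altogether,
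$$Wf(x)\lesssim1+q\sigma\log(2/\sigma)+q\sum_{j\ge j_0}j2^{-j/2}\lesssim1+q\sigma^{1/3}.$$
The proposition follows with $c_0=c_1/12$. ∎

**Passage to weak $L^p$.** Let $f$ be any dyadic step function, and put
$$W^*f=\sup_{n,l}\Big|\sum_{|I|>2^{-l}}n_Id_I(n)h_I\Big|.$$
The complementary tail has modulus $|W_{n'}f|$, where $n'$ is $n$ with its lowest $l$ digits set to zero. Thus $Wf\le W^*f\le2Wf$. Splitting $f$ into four nonnegative parts, Proposition 7 gives a constant $1\le B\lesssim\Theta(q)$, independent of $f$, such that
$$|\{W^*f>B\|f\|_p\}|\le1/8.\tag{19}$$

The set $\{W^*f>t\}$ is the union of the maximal dyadic intervals $Q$ on which $\sup_n|\sum_{I\supsetneq Q}n_Id_I(n)h_I|>t$. On such an interval,
$$W^*f\le t+\langle|f|\rangle_{Q^\uparrow}+W_Q^*f,$$
where $W_Q^*$ is $W^*$ rescaled to $Q$.

Let $M_pf=(M|f|^p)^{1/p}$, with $M$ the dyadic maximal operator. If $Q$ meets $\{M_pf\le t/(2B)\}$, the middle term is at most $t/2$. In that case (19) also gives $|\{W_Q^*f>t/2\}|\le|Q|/8$. Hence
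$$|\{W^*f>2t\}|\le\tfrac18|\{W^*f>t\}|+(2B/t)^p\|f\|_p^p.$$
Multiply by $(2t)^p$ and take the supremum over $t$. Since $2^p/8\le1/2$ and $W^*f$ is bounded, we get $\|W^*f\|_{p,\infty}\le8B\|f\|_p$.

Finally, let $\mathbb E_k$ denote averaging over dyadic intervals of length $2^{-k}$. For general $f\in L^p$, we have $W_nf=W_n\mathbb E_kf$ when $n\le2^k$. Letting $k\to\infty$ proves the upper bound. ∎

## 5. The lower bound in Theorem 1

**Proposition 8.** For $n=2^\nu\ge2$ there are $m\le3n^2$ and a Walsh polynomial $P$, with spectrum in $[0,2^{5n^2})$ and values in $\{0,2^m\}$, such that $\int P=1$ and
$$WP\gtrsim n^{3/2}$$
outside a set of measure at most $12/n$.

*Proof.* Divide the first $\ell=n(\nu+n+1)\le2n^2$ Rademacher functions into $n$ consecutive blocks of equal length. In block $j$, let the first $\nu$ functions encode an *address* $\tau_j(y)\in\{1,\dots,n\}$. Let $\xi_j(y)$ be the sign of the sum of the other $n+1$ functions. As $n+1$ is odd, $\xi_j=\pm1$ and $\int\xi_j=0$. For $1\le j,\tau\le n$, put
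$$g_{j,\tau}(y)=\begin{cases}\xi_j(y),&\tau_j(y)=\tau,\\1,&\text{otherwise.}\end{cases}$$
Then $\int g_{j,\tau}=1-1/n$.

List these $n^2$ functions together with $r_0,\dots,r_{\ell-1}$ as $g_0,\dots,g_{m-1}$, where $m=n^2+\ell$. Define
$$P=\prod_{i<m}(1+g_ir_{\ell+i})=\sum_{M<2^m}w_{2^\ell M}\,g^M,\qquad g^M=\prod_ig_i^{M_i}.$$
Each $g^M$ depends only on the first $\ell$ digits. This gives the assertions about the spectrum and the integral. It also gives, for $N<2^\ell$,
$$W_{2^\ell M+N}P-W_{2^\ell M}P=w_{2^\ell M}\,W_N(g^M).$$

Fix $x$, and let $F=\prod_jg_{j,\tau_j(x)}$. For every $N<2^\ell$ there is $M$ with $g^M=w_NF$. Write $\Delta_k=\mathbb E_{k+1}-\mathbb E_k$. By (16),
$$2WP(x)\ge\max_{N<2^\ell}\Big|\sum_{k<\ell}N_k\Delta_kF(x)\Big|\ge\frac12\sum_{k<\ell}|\Delta_kF(x)|.$$
If $k$ is one of the last $n+1$ indices in block $j$, independence of the blocks gives
$$|\Delta_kF(x)|=(1-1/n)^{n-j}|\Delta_k\xi_j(x)|\ge e^{-1}|\Delta_k\xi_j(x)|.$$
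Thus $WP\ge(4e)^{-1}\sum_jv_j$, where $v_j=\sum_k|\Delta_k\xi_j|$.

The $v_j$ are independent. With $k$ ranging over the last $n+1$ indices of block $j$, Khintchine's inequality and Cauchy–Schwarz give
$$\int v_j\ge\sum_k\int r_k\xi_j=\int\Big|\sum_kr_k\Big|\ge\sqrt{\frac{n+1}3},\qquad\int v_j^2\le n+1.$$
By Chebyshev's inequality, $\sum_jv_j\ge\frac n2\sqrt{(n+1)/3}$ outside a set of measure at most $12/n$. ∎

For large $q$, choose $n=2^\nu$ with $n^2\le q<4n^2$. Then
$$\|P\|_p=2^{m/q}\le8,\qquad\|WP\|_{p,\infty}\gtrsim n^{3/2}\gtrsim q^{3/4}.$$
For bounded $q$, take $f=1$. This completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

**Part 1.** If $|g|\le2^q$, then
$$\|g\|_p\le2\|g\|_1^{1-1/q}\le4(\|g\|_1+2^{-q}).$$
Let $f_0=f\mathbf 1_{|f|\le2}$. For $k\ge1$, let $f_k$ be the part of $f$ where $2^{2^{k-1}}<|f|\le2^{2^k}$. Apply Theorem 1 with $q=2^k$, and use $\|\cdot\|_{1,\infty}\le\|\cdot\|_{p,\infty}$ on $[0,1)$. This gives
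$$|\{Wf_k>k^{-2}\}|\lesssim k^22^ke^{-c_0\sqrt k}\big(\|f_k\|_1+2^{-2^k}\big).$$
The right side is summable by hypothesis, since $c<c_0$. By Borel–Cantelli, $\sum_kWf_k<\infty$ almost everywhere. The case $p=2$ of Theorem 1 and density of Walsh polynomials give $W_nf_k\to f_k$ almost everywhere for each $k$. Dominated convergence in $W_nf=\sum_kW_nf_k$ finishes the proof.

**Part 2.** For $q=2^k$ we have $\|\mathbb E_qf\|_p\le2\|f\|_1$. Hence
$$\Big|\Big\{\max_{n\le2^q}|W_nf|>k^2\Theta(q)\Big\}\Big|\lesssim k^{-2}\|f\|_1.$$
Apply Borel–Cantelli, and note that $k^2e^{-c_0\sqrt k}=o(e^{-c\sqrt k})$.

**Part 3.** Choose increasing powers of two $n_k$ such that, with $d_k=5n_k^2$,
$$\Psi(2^{d_k+1})\le8^{-k}n_k^{3/2}.$$
Let $P_k$ be the corresponding polynomials from Proposition 8, and put $a_k=2^kn_k^{-3/2}\le4^{-k}$. Define
$$f=\sum_{k\ge1}a_kr_{d_k}P_k,\qquad g=\sum_{k\ge1}4^{-k}r_{d_k}P_k.$$
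Both series converge in $L^1$. Almost everywhere, only finitely many $P_k$ are nonzero and $|f|\le\max_k2^ka_kP_k$. Therefore
$$\int|f|\Psi(|f|)\le\sum_k2^ka_k\Psi(2^{d_k+1})\le\sum_k2^{-k}<\infty.$$

The $k$th summand has spectrum in $[2^{d_k},2^{d_k+1})$, and these ranges are disjoint. So, for $N\le2^{d_k}$,
$$W_{2^{d_k}+N}f-W_{2^{d_k}}f=a_kr_{d_k}W_NP_k.$$
Since $\sum_k1/n_k<\infty$, almost every point satisfies $WP_k\gtrsim n_k^{3/2}$ for all large $k$. At such a point, the displayed difference has modulus $\gtrsim2^k$ for some $N$. The corresponding difference for $g$ has modulus $\gtrsim2^k\Psi(2^{d_k+1})$. Both conclusions follow. ∎
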